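\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bF}{\mathbb F}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hPhi}{\widehat\Phi}
\newcommand{\tu}{\tilde u}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Dsing}{D^{\mathrm{sing}}}

\begin{document}

\title[Frame flows of dispersing billiards]{The Bernoulli Property for Frame Flows\\ of Dispersing Billiards}
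\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the frame flow of a finite horizon Sinai billiard is Bernoulli, in every dimension and for arbitrary $C^3$ scatterers of positive curvature. The same holds on every closed negatively curved manifold from which a small ball has been removed, with no pinching assumption and no exceptional dimension. This includes K\"ahler manifolds, whose frame flows are not ergodic in the absence of the obstacle. Along the way, we obtain a Lipschitz regularity theorem for measurable functions invariant under the stable and unstable holonomies.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

The frame flow of a Riemannian manifold carries an orthonormal frame, by parallel transport, along the geodesic tangent to its first vector. In negative curvature it is a basic example of a partially hyperbolic system, and the problem of deciding when it is ergodic goes back to Brin, see \cite{Br}. The answer is sensitive to both the dimension and the metric. Brin and Gromov \cite{BG} proved ergodicity in odd dimensions other than seven. In the remaining dimensions, ergodicity was obtained under pinching conditions \cite{BK,BP,CLMS}; see \cite{Wu} for the latest developments, including the fact that ergodicity implies exponential mixing. Some condition is necessary: on a K\"ahler manifold of real dimension at least four, the K\"ahler form evaluated on the first two vectors is a nonconstant first integral.

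The same problem arises for dispersing billiards, where the whole frame is reflected at each collision. In dimension three this is the law followed, in geometrical optics, by the plane of polarisation of a light ray among perfectly conducting mirrors. Much is known about the underlying billiard flow. Ergodicity was proved by Sinai \cite{Si} in dimension two. In higher dimensions it was studied in \cite{SC,KSS}, and established for algebraic scatterers in \cite{BCST1} and under a growth hypothesis in \cite{BBT}. Exponential mixing of the collision map was proved in \cite{BT} under a complexity hypothesis, and recently in \cite{CCL} for spherical scatterers in dimension three. None of these works deals with frames, and we know of no published result on ergodicity of the frame flow of a dispersing billiard in dimension at least three.

The argument of Brin and Gromov does not transfer directly. It starts from a reduction of the structure group which is continuous over a whole sphere of directions. For a billiard, Hopf's method gives only a measurable reduction, since singularities cut the stable and unstable manifolds at all scales. Moreover, in dimension $d\ge3$ the singularity sets have a complicated geometry \cite{BCST2}. Even with continuity in hand, the topology of the sphere would leave the even dimensions and dimension seven undecided.

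In the present paper we solve the problem for all dispersing tables satisfying the hyperbolicity conditions below (Theorem~\ref{main}). The answer is simpler than for closed manifolds: the frame flow is always Bernoulli. There are two steps.

The first step is a regularity result (Theorem~\ref{regular}). A function invariant under the holonomies has bounded variation, because the points with an invariant manifold shorter than $h$ have measure $O(h)$. The singular part of its derivative is a covector valued measure whose images under the flow have bounded mass, and hyperbolicity forces such a measure to vanish. This argument uses only that the singularity sets are countable unions of $C^1$ hypersurfaces with known conormals. It needs neither algebraicity nor a complexity bound.

The second step exploits grazing collisions. A tangent trajectory is a limit of trajectories which miss the obstacle, and also of trajectories which hit it. The former leave the frame unchanged and the latter reflect it. A continuous invariant must therefore be symmetric under this reflection. An index argument on the hemisphere of outgoing directions at a single boundary point then shows that it is symmetric under all reflections.

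\subsection{The main results (Theorems~\ref{main} and \ref{regular}, Corollary~\ref{examples})}

Let $M$ be a smooth closed Riemannian manifold of dimension $d\ge2$, and let $Q\subset M$ be a compact connected domain with nonempty $C^3$ boundary. Write $n$ for the unit normal to $\partial Q$ pointing into $Q$, and $K=\nabla n$ for the shape operator. For a unit vector $v$, let $R_v=R(\cdot,v)v$ be the curvature operator on $v^\perp$. We assume the following.
\begin{itemize}
\item[(D1)] $K$ is positive definite at every point of $\partial Q$.
\item[(D2)] The sectional curvature is nonpositive on $Q$.
\item[(D3)] Every geodesic $\bR\to Q$ has a velocity $v$ at which $R_v$ is negative definite.
\end{itemize}
The geodesics in (D3) are allowed to touch the boundary. If $M$ is flat, (D3) says that there is no such geodesic, which is the usual finite horizon condition. If $M$ is negatively curved, (D3) holds automatically.

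Let $\Omega$ be the unit tangent bundle over $Q$, with normalised Liouville measure $m$, and let $\Phi_t$ be the billiard flow. Let $\bF$ be the bundle of all orthonormal frames $p=(q;e_1,\dots,e_d)$ over $Q$. The projection $\pi(p)=(q,e_1)$ makes $\bF$ a principal bundle over $\Omega$ with group $G=O(d-1)$, acting on the right. The \emph{frame flow} $\hPhi_t$ transports $p$ parallel to itself along the trajectory of $\pi(p)$ and, at a collision at $q\in\partial Q$, applies the reflection
\[
S_q w=w-2\langle w,n\rangle n
\]
to every vector of the frame. It commutes with $G$ and preserves the probability measure $\widehat m$ which is locally the product of $m$ and Haar measure. A piece of orbit is \emph{regular} if it is nowhere tangent to $\partial Q$. Almost every orbit is regular for all times.

\begin{theorem}[Bernoulli property of the frame flow]\label{main}
Under {\rm (D1)--(D3)}, the flow $(\hPhi_t,\widehat m)$ is ergodic and mixing. It is a Bernoulli flow.
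\end{theorem}

\begin{cor}[Sinai billiards and negatively curved manifolds with obstacles]\label{examples}
In every dimension $d\ge 2$, the frame flow is Bernoulli on each of the following tables.
\begin{itemize}
\item[a)] A flat torus $\bT^d$ minus finitely many convex scatterers with disjoint closures and $C^3$ boundaries of positive curvature, provided the horizon is finite.
\item[b)] A closed connected manifold of negative sectional curvature, minus one open ball of any radius smaller than the injectivity radius.
\end{itemize}
\end{cor}

An explicit three-dimensional table as in a) is given in \cite{Es}. For such a table, mixing means that any absolutely continuous ensemble of polarised rays becomes asymptotically unpolarised. Part b) applies in particular to complex and quaternionic hyperbolic manifolds, and to quotients of the Cayley hyperbolic plane.

To state the regularity theorem, we write $p\sim_s p'$ if the two frames have regular forward orbits, the distance between their positions in $Q$ tends to zero exponentially as $t\to+\infty$, and $\phi(\hPhi_tp)-\phi(\hPhi_tp')\to0$ for every continuous $\phi$ with compact support in the interior of $\bF$. The relation $\sim_u$ is defined in the same way, with $t\to-\infty$. Both relations are preserved by $\hPhi_t$ and by $G$.

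\begin{defin}[Admissible functions]\label{adm}
Let $\rho$ be a unitary representation of $G$ on a finite dimensional space $V$. A Borel function $u:\bF\to V$ is admissible, with constant $L$, if there is a flow invariant set $\cG\subset\Omega$ of full measure, made of regular orbits, such that for all $p,p'\in\pi^{-1}\cG$:
\begin{itemize}
\item[(A1)] $|u(p)|\le L$, and $u(pg)=\rho(g)^{-1}u(p)$ for all $g\in G$;
\item[(A2)] $|u(\hPhi_tp)-u(p)|\le L|t|$ for all $t$;
\item[(A3)] $u(p)=u(p')$ whenever $p\sim_sp'$ or $p\sim_up'$.
\end{itemize}
\end{defin}

If $u$ is admissible, then so is $u\circ\hPhi_t$ for every $t$, with the same constant.

\begin{theorem}[Lipschitz regularity]\label{regular}
Under {\rm (D1)--(D3)}, every admissible function agrees almost everywhere with a function which is locally Lipschitz on the interior of $\bF$.
\end{theorem}

In particular, an admissible function is continuous across all the singularity sets of the billiard.

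\begin{remark}[On the scope of the results]
Ergodicity of $\Phi_t$ is not assumed; it is recovered in the course of the proof. The K\"ahler examples show that the boundary must be nonempty. We do not treat flat tables with infinite horizon, for which the uniform estimates of Lemma~\ref{hyp} fail, and we obtain no rate of mixing.
\end{remark}

Section~\ref{sec:cones} recalls the linearised dynamics and states the facts which we quote from Pesin theory. In Section~\ref{sec:prelim} we estimate the size of stable and unstable fronts, lift them to $\bF$, and use them to join nearby frames. Theorem~\ref{regular} is proved in Section~\ref{sec:reg}. The argument with grazing collisions occupies Section~\ref{sec:graze}, and Section~\ref{sec:end} derives Theorem~\ref{main} and its corollary. Two lemmas which are classical for flat tables are proved in Appendix~\ref{app}.

\medskip
{\bf Notation.} We set $N=2d-1=\dim\Omega$. For $\ve>0$, we let $\Omega_\ve$ be the set of unit vectors based at points of $Q$ at distance more than $\ve$ from $\partial Q$. The positive constants $C$ and $c$ may change from line to line. They may depend on the table, on $\ve$ and on $\rho$, but not on the function $u$, the time $t$ or the scale $h$.

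\section{Hyperbolicity of the billiard flow}\label{sec:cones}

\subsection{Trajectories near the boundary}\label{sec:collar}

Let $f$ be the signed distance to $\partial Q$, positive in the interior of $Q$. It is $C^3$ on a two-sided collar of $\partial Q$ in $M$. By (D1), if the collar is thin enough, the Hessian of $f$ is nonnegative, and is positive definite on $\ker df$. Hence, along a unit speed geodesic in the collar,
\begin{equation}\label{convex}
\ddot f\ge0,\qquad\text{and}\qquad \ddot f\ge c\quad\text{whenever }|\dot f|\le 1/2 .
\end{equation}
A geodesic which leaves $\partial Q$ therefore crosses the collar before it can return. So each \emph{flight}, that is, each geodesic piece of a trajectory between consecutive collisions, lasts at least some $\tau_{\min}>0$. We fix $0<t_0<\min\{1,\tau_{\min}\}/10$, smaller than the width of the collar.

By \eqref{convex}, each visit of a trajectory to $\{f\le\ve\}$ lasts $O(\sqrt\ve)$, and distinct visits are separated by a time bounded below. We always take $\ve$ so small that
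\begin{equation}\label{half}
\text{a regular orbit spends at least half of every unit time interval in }\Omega_\ve .
\end{equation}

\subsection{Stable and unstable cones}

Let $\alpha$ be the contact form on $\Omega$. At $x=(q,v)$, vectors in $\ker\alpha$ are pairs $Y=(J,J')\in v^\perp\times v^\perp$. Along regular orbits, $D\Phi_t$ preserves $\ker\alpha$ and the symplectic form
\[
\omega(Y_1,Y_2)=\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle .
\]
During a flight, $J''=-R_vJ$. Consider a collision with incoming and outgoing velocities $v^\mp$, and put $\cos\vf=\langle v^+,n\rangle$. The variation of the collision point is
\begin{equation}\label{dr}
\delta r=J^-+\delta t\,v^-\in T\partial Q,
\end{equation}
where $\delta t$ is the variation of the collision time. Differentiating $v^+=S_qv^-$ gives
\begin{equation}\label{coll}
J^+=S_qJ^-,\qquad (J')^+-S_q(J')^-=-2\langle v^-,K\delta r\rangle n+2\cos\vf\,K\delta r=:\Theta J^+ .
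\end{equation}
The operator $\Theta$ is symmetric, and
\begin{equation}\label{theta}
\langle\Theta J^+,J^+\rangle=2\cos\vf\,\langle K\delta r,\delta r\rangle\ge c\cos\vf\,|J^+|^2 .
\end{equation}
These formulas are standard, see e.g. \cite{BCST2}. They show that $\langle J,J'\rangle$ is nondecreasing in time. The next lemma is proved in Appendix~\ref{app}. It has an evident counterpart for reversed time.

\begin{lemma}[Uniform hyperbolicity]\label{hyp}
There are $t_1,c>0$ with the following property. Let an orbit be regular on $[0,T]$, and let $B(0)\ge0$ be symmetric. Then the image at time $t\in[0,T]$ of the subspace $\{J'=B(0)J\}$ is of the form $\{J'=B(t)J\}$, where $B(t)\ge0$, and $B(t)\ge c$ if $t\ge t_1$. For each $s>0$ there is $C_s$ such that $B(t)\le C_s$ whenever $[t-s,t]\subset[0,T]$ contains no collision. Vectors in these subspaces satisfy
\[
|J(t)|\ge c\,e^{c(t-t')}|J(t')|,\qquad 0\le t'\le t\le T .
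\]
\end{lemma}

\begin{cor}[Growth of tangent vectors]\label{grow}
Let $Y=(J,J')\ne0$ be based at $x$.
\begin{itemize}
\item[a)] If $\langle J,J'\rangle>0$ and the forward orbit of $x$ is regular, then $|D\Phi_tY|\to\infty$ as $t\to+\infty$.
\item[b)] If $\langle J,J'\rangle<0$ and the backward orbit of $x$ is regular, then $|D\Phi_tY|\to\infty$ as $t\to-\infty$.
\item[c)] If the whole orbit of $x$ is regular, then $|D\Phi_tY|\to\infty$ in at least one direction of time.
\end{itemize}
\end{cor}

\begin{proof}
For a), apply Lemma~\ref{hyp} to $B(0)=J'\otimes J'/\langle J,J'\rangle$. Part b) follows by reversing time. For c), it is enough to see that $\langle J,J'\rangle$ cannot vanish at all times. If it did, then $|J'|^2-\langle R_vJ,J\rangle$ would vanish, so that $J'=0$, $J\neq0$ and $R_vJ=0$ at all times. By \eqref{theta} there would be no collisions, and this contradicts (D3).
\end{proof}

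Formula \eqref{dr} by itself bounds $|\delta r|$ only by $|J^-|/\cos\vf$. The following bound does not degenerate at grazing collisions.

\begin{lemma}[Displacement of the collision point]\label{disp}
At every nontangential collision,
\[
|\delta t|\le|\delta r|\le C\big(|J^-|+|(J')^-|+|(J')^+|\big).
\]
\end{lemma}

\begin{proof}
The first inequality holds because the sum in \eqref{dr} is orthogonal. Since $K\delta r\perp n$, the normal component of \eqref{coll} gives $2|\langle v^-,K\delta r\rangle|\le|(J')^-|+|(J')^+|$. Hence, by (D1),
\[
c|\delta r|^2\le\langle K\delta r,\delta r\rangle=\langle K\delta r,J^-\rangle+\delta t\,\langle K\delta r,v^-\rangle
\le C|\delta r|\big(|J^-|+|(J')^-|+|(J')^+|\big).\qedhere
\]
\end{proof}

\subsection{Facts from Pesin theory}\label{sec:pesin}

Take a cross section made of the collision space and finitely many discs transverse to the flow, so that the return time is bounded. The return map preserves a smooth measure. The $\eta$-neighbourhood of its singularity set has measure $O(\eta)$. By the implicit function theorem, the first two derivatives of the map and of its inverse are bounded by a negative power of the distance to the singularities. Its Lyapunov exponents are nonzero by Lemma~\ref{hyp}. It is thus a hyperbolic map with singularities in the sense of Katok and Strelcyn \cite{KS}. We use the following consequences of their theory. For flat tables, see also \cite{KSS,BCST2}.

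\begin{itemize}
\item[(P1)] For almost every $x$, the points whose forward (respectively backward) orbits approach that of $x$ exponentially form an immersed $C^1$ manifold $W^s(x)$ (respectively $W^u(x)$). The tangent spaces of these two manifolds at $x$ span $\ker\alpha$.
\item[(P2)] (Absolute continuity.) A null set $\cZ\subset\Omega$ meets $W^s(x)$ and $W^u(x)$ in sets of zero leaf volume, for almost every $x$. If $\cZ$ is also flow invariant, then for almost every pair $(x,x')$ no point of $\cZ$ lies on both $\bigcup_t\Phi_tW^s(x)$ and $\bigcup_t\Phi_tW^u(x')$.
\item[(P3)] A function measurable with respect to the Pinsker $\sigma$-algebra of $\Phi_t$ is constant along the manifolds $W^s$ and $W^u$, outside a null set.
\end{itemize}
The second statement in (P2) combines the first one, for $W^u(x')$, with absolute continuity of the stable holonomy. No bound on Jacobians will be needed. Fact (P3) is used only for the Bernoulli property, and not for ergodicity or mixing.

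\section{Preliminary lemmas}\label{sec:prelim}

\subsection{Size of stable and unstable fronts}

A \emph{front} is a $C^{1,1}$ hypersurface in the interior of $Q$, equipped with a unit normal field. We view it as a Lipschitz submanifold of $\Omega$. Its tangent vectors are pairs $(J,BJ)\in\ker\alpha$, where $B$ is its shape operator.

\begin{defin}[Stable fronts]\label{def:front}
Let $x=(q,v)\in\Omega_\ve$. A stable front of radius $h$ centred at $x$ is a front through $x$ which, in normal coordinates at $q$, is a graph over the disc of radius $h$ in $v^\perp$, and which has the following properties. Its shape operator lies between $-C$ and $-c$. All its points have regular forward orbits. Every tangent vector $Y$ to a Lipschitz curve in the front satisfies
\begin{equation}\label{contract}
|D\Phi_tY|\le Ce^{-ct}|Y|,\qquad t\ge0,
\end{equation}
both one-sided values being included at collision times. Unstable fronts are defined by reversing time.
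\end{defin}

The constants in this definition are fixed by the next lemma. The lemma is a form of the estimate of Sinai and Chernov \cite{SC} on the size of invariant manifolds. Since the exponent one in its conclusion is essential for us, we give a proof in Appendix~\ref{app}.

\begin{lemma}[Short fronts are rare]\label{size}
For every small $h>0$ there is a Borel set $\cE_h$ with $m(\cE_h)\le Ch$, such that each $x\in\Omega_\ve\setminus\cE_h$ is the centre of a stable front and of an unstable front of radius $h$.
\end{lemma}

\subsection{Lifting fronts to the frame bundle}

\begin{lemma}[The holonomies are Lipschitz]\label{lift}
Let $x$ and $x'$ be joined by a Lipschitz curve of length $\ell$ in a stable front. For each $p\in\pi^{-1}(x)$ there is $p'\in\pi^{-1}(x')$ with $p\sim_sp'$ and $\operatorname{dist}(p,p')\le C\ell$. The same holds for unstable fronts and $\sim_u$.
\end{lemma}

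\begin{proof}
Parametrise the curve by arclength $s\in[0,\ell]$, and choose a Lipschitz lift $p(s)$ with $p(0)=p$. Let $e_i(s,t)$ be the vectors of the frame $\hPhi_tp(s)$, and consider the antisymmetric matrix
\[
\Xi(s,t)=\big(\langle e_i,\nabla_se_j\rangle\big)_{2\le i,j\le d}.
\]
The derivative $\partial_s\hPhi_tp(s)$ consists of three parts: the displacement $J$, the vector $\nabla_se_1=J'$, and $\Xi$.

During a flight the frame is parallel in $t$, so $\partial_t\Xi_{ij}=\langle e_i,R(e_1,J)e_j\rangle=O(|J|)$. At a collision we differentiate $e_j^+=S_qe_j^-$ along the curve of collision points. The variation of the collision time does not contribute, because $\nabla_te_j=0$. Hence $\Xi$ jumps by $O(|\delta r|)$. By \eqref{contract} and Lemma~\ref{disp}, both $|J|$ and $|\delta r|$ are $O(e^{-ct})$. Collisions are at least $\tau_{\min}$ apart. Therefore $\Xi(s,t)$ has a limit $\Xi(s,\infty)$, and
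\[
|\Xi(s,t)-\Xi(s,\infty)|\le Ce^{-ct}.
\]

Replacing $p(s)$ by $p(s)k(s)$, with $k(s)\in G$, replaces $\Xi$ by $k^{-1}\Xi k+k^{-1}\partial_sk$. We choose $k$ to solve $\partial_sk=-\Xi(s,\infty)k$ with $k(0)=\mathrm{Id}$. For the new lift,
\[
|\partial_s\hPhi_tp(s)|\le Ce^{-ct},\qquad t\ge0 .
\]
Let $p'$ be its endpoint. At $t=0$ we obtain $\operatorname{dist}(p,p')\le C\ell$. The positions at time $t$ form a curve of length at most $Ce^{-ct}\ell$. If $t$ is large and one endpoint of this curve lies in a given compact subset of the interior of $Q$, the curve avoids $\partial Q$, and then $\operatorname{dist}(\hPhi_tp,\hPhi_tp')\le Ce^{-ct}\ell$. So $p\sim_sp'$.
\end{proof}

\subsection{Joining nearby points}

\begin{lemma}[Local product structure]\label{bracket}
There is $C_0\geq 1$ such that the following holds for all small $h$. Suppose that $x,x'\in\Omega_\ve$ are at distance at most $h$, that $x$ is the centre of a stable front of radius $C_0h$, and that $x'$ is the centre of an unstable front of radius $C_0h$. Then there are $z$ in the first front and $z'$ in the second with $z'=\Phi_tz$ and $|t|\le Ch$.
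\end{lemma}

\begin{proof}
Write $x=(q,v)$. Let $\beta^s$ and $\beta^u$ be the signed distance functions to the two hypersurfaces, increasing in the direction of motion. If $C_0$ is large, they are defined and $C^{1,1}$ on the ball of radius $C_0h/2$ about $q$. The graphs of their gradients are obtained by flowing the two fronts.

Let $\Pi$ be the image under $\exp_q$ of the disc of radius $C_0h/3$ in $v^\perp$. The tangent spaces of $\Pi$ make angles $O(C_0h)$ with the level sets of $\beta^s$ and $\beta^u$, and the second fundamental form of $\Pi$ is $O(C_0h)$. By the bounds on the shape operators of the fronts, the restriction of $\beta^u-\beta^s$ to $\Pi$ has Hessian at least $c$ when $h$ is small. Its gradient at $q$ is at most $Ch$. These two constants do not depend on $C_0$. So, for $C_0$ large, this restriction has an interior minimum $q_*$.

At $q_*$, the unit vectors $\nabla\beta^s$ and $\nabla\beta^u$ have the same component along $\Pi$ and point to the same side of $\Pi$. They are therefore equal. The orbit through this vector meets both fronts within time $Ch$.
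\end{proof}

\section{Regularity of admissible functions (Theorem~\ref{regular})}\label{sec:reg}

Let $u$ be admissible with constant $L$. Cover the closure of $\Omega_\ve$ by finitely many coordinate charts, relatively compact in the interior of $\Omega$, in which $m$ is Lebesgue measure. Over each chart fix a smooth section $\varsigma$ of $\pi$, and put $\tu=u\circ\varsigma$. By (A1), $u$ is locally Lipschitz if and only if the functions $\tu$ are.

We use the following properties of a function $w$ of bounded variation on an open subset of $\bR^N$. They are Lemma~3.76, Theorem~3.77 and Theorem~3.83 of \cite{AFP}.
\begin{itemize}
\item[(BV1)] The measure $|Dw|$ vanishes on sets of zero $(N-1)$-dimensional Hausdorff measure.
\item[(BV2)] On a $C^1$ hypersurface with unit conormal $\nu$, the measure $Dw$ has density $(w^+-w^-)\otimes\nu$ with respect to surface measure, where $w^\pm$ are the traces of $w$.
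\item[(BV3)] The function $w$ is approximately differentiable almost everywhere, and its approximate differential is the density of the absolutely continuous part of $Dw$.
\end{itemize}
We write $\Dsing w$ for the part of $Dw$ which is singular with respect to Lebesgue measure.

\subsection{Bounded variation}

\begin{proposition}\label{BV}
Each $\tu$ has bounded variation, with total variation at most $CL$. The density of the absolutely continuous part of $D\tu$ is bounded by $CL$.
\end{proposition}

\begin{proof}
We work in slightly larger charts, and apply the lemmas of Section~\ref{sec:prelim} with a smaller $\ve$. Let $x,x'\in\cG$ satisfy the assumptions of Lemma~\ref{bracket}, and let $z,z'$ be the points which it provides. By (P2), applied to the complement of $\cG$, we have $z,z'\in\cG$ for almost every such pair.

Starting from $\varsigma(x)$, use Lemma~\ref{lift} to reach a frame over $z$. Flow to a frame over $z'$, and use Lemma~\ref{lift} again to reach a frame $p'$ over $x'$. Then $p'$ is within $Ch$ of $\varsigma(x)$, and $|u(p')-\tu(x)|\le CLh$ by (A2) and (A3). Moreover $p'=\varsigma(x')g$ with $g$ within $Ch$ of the identity. By (A1),
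\begin{equation}\label{pair}
|\tu(x)-\tu(x')|\le CLh .
\end{equation}

This applies to almost every pair at distance at most $h$ with both points outside $\cE_{C_0h}$. By Lemma~\ref{size}, the remaining pairs at distance at most $h$ have measure $O(h^{N+1})$, and for them we use $|\tu|\le L$. Hence
\[
\iint_{\operatorname{dist}(x,x')\le h}|\tu(x)-\tu(x')|\,dx\,dx'\le CLh^{N+1}.
\]
Let $\eta_h$ be a standard mollifier supported in a ball of radius $ch$. Then
\[
|\nabla(\eta_h*\tu)(x)|\le Ch^{-N-1}\int_{\operatorname{dist}(x,x')\le h}|\tu(x')-\tu(x)|\,dx' .
\]
So $\|\nabla(\eta_h*\tu)\|_{L^1}\le CL$ for all small $h$, which proves the first assertion.

By (BV3) and Lemma~\ref{size}, almost every $x_0$ is a point of approximate differentiability of $\tu$, and a density point of the complement of $\cE_\delta$ for some $\delta>0$. Let $A$ be the approximate differential at $x_0$. For $C_0h<\delta$, inequality \eqref{pair} holds for almost every pair of points outside $\cE_\delta$ in the ball of radius $h/2$ about $x_0$. Thus $|A(x-x')|\le2CLh$ for a proportion of the pairs in this ball which tends to one as $h\to0$. This gives $|A|\le CL$, with a larger $C$.
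\end{proof}

\subsection{The singularity sets}

Let $Z^+$ (respectively $Z^-$) be the set of points of $\Omega_\ve$ whose forward (respectively backward) orbit is not regular. A covector on $\Omega$ which vanishes on the direction of the flow can be written as $\omega(Y,\cdot)$ on $\ker\alpha$, for a unique $Y\in\ker\alpha$. We call $Y$ its \emph{dual vector}.

\begin{lemma}[Conormals to the singularities]\label{sing}
The set $Z^+$ is a countable union of $C^1$ hypersurfaces, tangent to the flow, whose conormals have dual vectors satisfying $\langle J,J'\rangle<0$. The same holds for $Z^-$, with $\langle J,J'\rangle>0$. The set $Z^+\cap Z^-$ has zero $(N-1)$-dimensional Hausdorff measure.
\end{lemma}

\begin{proof}
Let $x\in Z^+$, and let $t_*>0$ be the time of its first tangency. The map $\Phi_{t_*-s}$ is a $C^1$ diffeomorphism near $x$ for small $s>0$. For $y$ near $x$, continue the trajectory of $\Phi_{t_*-s}y$ as a geodesic of $M$. By \eqref{convex}, the function $f$ has a unique local minimum on this geodesic at a time close to $t_*$, and this minimum is nondegenerate. Its value $F(y)$ is a $C^1$ function of $y$, constant along the flow, and
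\[
dF_x(Y)=\langle n,J(t_*)\rangle=\omega\big(D\Phi_{t_*}Y,(0,n)\big),
\]
where the values at $t_*$ are limits from the left.

So $dF_x\ne0$, and $\{F=0\}$ is a $C^1$ hypersurface near $x$. It consists of the nearby points whose first tangency occurs at a time close to $t_*$. Up to sign, the dual vector of $dF_x$ is the Jacobi field with $(J,J')=(0,n)$ at time $t_*$. For this field, $\langle J,J'\rangle<0$ just before $t_*$, and hence at all earlier times. The same description applies at each point of the hypersurface. The set of pairs $(x,t_*)$ is second countable, so countably many of these hypersurfaces cover $Z^+$.

The statement for $Z^-$ follows by reversing time. Since $\langle J,J'\rangle$ has opposite signs on the two kinds of dual vectors, a hypersurface of $Z^+$ is transverse to a hypersurface of $Z^-$ wherever they meet. Hence $Z^+\cap Z^-$ is a countable union of submanifolds of dimension $N-2$.
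\end{proof}

\subsection{Vanishing of the singular part}

A change of section multiplies $\tu$ by a smooth unitary matrix function, and multiplies $\Dsing\tu$ by the same function. Measuring covectors in the Riemannian metric, we therefore have a well defined measure
\[
\lambda_u=|\Dsing\tu|\quad\text{on }\Omega_\ve .
\]
Locally we write $\Dsing\tu=\xi\,\lambda_u$, where $\xi$ is a $V$-valued covector of unit Hilbert--Schmidt norm.

\begin{proposition}\label{nosing}
The measure $\lambda_u$ is zero.
\end{proposition}

\begin{proof}
For $t\in\bR$, let $O_t$ be the open set of $x\in\Omega_\ve$ whose orbit is regular between times $0$ and $t$, and for which $\Phi_tx\in\Omega_\ve$. On $O_t$, the map $\Phi_t$ is a volume preserving $C^1$ diffeomorphism onto its image. Put $u_t=u\circ\hPhi_{-t}$. On $\Phi_tO_t$ we have locally $\tu_t=\rho(k_t)\,(\tu\circ\Phi_{-t})$, for a $C^1$ function $k_t$ with values in $G$. The derivative of $k_t$ contributes only to the absolutely continuous part of $D\tu_t$. Since $\Phi_t$ has Jacobian one, the change of variables formula gives
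\[
\lambda_{u_t}(\Phi_tO_t)=\int_{O_t}\big|\xi(x)\circ(D_x\Phi_t)^{-1}\big|\,d\lambda_u(x).
\]
Let $w_t(x)$ be the integrand, extended by zero outside $O_t$. The function $u_t$ is admissible with constant $L$, so Proposition~\ref{BV} gives $\int w_t\,d\lambda_u\le CL$ for all $t$. We integrate over $t\in[T,T+1]$ and apply Fatou's lemma. For $\lambda_u$-almost every $x$, we obtain
\begin{equation}\label{fatou}
\liminf_{T\to+\infty}\int_T^{T+1}w_t(x)\,dt<\infty
\quad\text{and}\quad
\liminf_{T\to-\infty}\int_T^{T+1}w_t(x)\,dt<\infty .
\end{equation}

By (A2), the derivative of $\tu$ along the flow is a bounded function. So $\xi$ vanishes on the direction of the flow, $\lambda_u$-almost everywhere. Fix a real orthonormal basis of $V$, and let $Y(x)\ne0$ be the dual vector of a nonzero component of $\xi(x)$. By invariance of $\omega$,
\[
w_t(x)\ge c\,|D_x\Phi_tY(x)|\qquad\text{for }x\in O_t .
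\]
In view of \eqref{half}, property \eqref{fatou} fails at $x$ if, in some direction of time, the orbit of $x$ is regular and $|D\Phi_tY(x)|$ tends to infinity. We check that this happens at $\lambda_u$-almost every point.

Outside $Z^+\cup Z^-$, it happens by Corollary~\ref{grow} c). The set $Z^+\cap Z^-$ is $\lambda_u$-null, by Lemma~\ref{sing} and (BV1). At $\lambda_u$-almost every point of $Z^+\setminus Z^-$, (BV2) and Lemma~\ref{sing} show that $Y(x)$ satisfies $\langle J,J'\rangle<0$. The backward orbit of such a point is regular, so Corollary~\ref{grow} b) applies. In the same way, Corollary~\ref{grow} a) applies at $\lambda_u$-almost every point of $Z^-\setminus Z^+$. Thus \eqref{fatou} both holds and fails $\lambda_u$-almost everywhere, and $\lambda_u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}]
By Propositions~\ref{BV} and \ref{nosing}, the distributional derivative of $\tu$ on $\Omega_\ve$ is a bounded function. So $\tu$ has a locally Lipschitz representative there. The number $\ve$ can be taken arbitrarily small.
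\end{proof}

\section{Grazing collisions and reflections (Proposition~\ref{fixed})}\label{sec:graze}

From now on we identify an admissible function with its continuous representative on the interior of $\bF$. By continuity, it satisfies (A1) everywhere, and (A2) along every regular piece of orbit with endpoints in the interior. The goal of this section is the following statement.

\begin{proposition}[Admissible functions are trivial]\label{fixed}
Every admissible function is constant, and its value is fixed by $\rho(G)$.
\end{proposition}

We begin with scalar functions, for which we use the contact structure.

\begin{lemma}\label{scalar}
Proposition~\ref{fixed} holds for the trivial representation.
\end{lemma}

\begin{proof}
Here $u$ is a locally Lipschitz function on the interior of $\Omega$. By (A3), (P2) and continuity, for almost every $x$ it is constant near $x$ on $W^s(x)$ and on $W^u(x)$. By Rademacher's theorem and (P1), $du=a\alpha$ for a locally bounded function $a$. In the sense of distributions,
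\[
0=\alpha\wedge d(du)=\alpha\wedge(da\wedge\alpha+a\,d\alpha)=a\,\alpha\wedge d\alpha .
\]
The form $\alpha\wedge d\alpha$ vanishes nowhere, so $a=0$. The interior of $\Omega$ is connected, so $u$ is constant.
\end{proof}

Fix any point $q\in\partial Q$, and consider the closed hemisphere of outgoing directions
\[
D=\{v\in T_qM:\ |v|=1,\ \langle v,n\rangle\ge0\}.
\]
Let $\bF_D$ be the set of frames at $q$ with first vector in $D$. If the first vector of $p$ lies in $\partial D$, it is fixed by $S_q$, so that $p$ and $S_qp$ lie in the same fibre of $\pi$. Let $\Psi_t$ be the frame flow of $M$, which ignores the boundary. By \eqref{convex}, $\Psi_tp$ lies over the interior of $Q$ for $p\in\bF_D$ and $0<t\le t_0$.

\begin{lemma}[Symmetry at grazing directions]\label{sym}
Let $u$ be admissible. The limit $u^+(p)=\lim_{t\downarrow0}u(\Psi_tp)$ exists and is continuous on $\bF_D$, and it satisfies {\rm (A1)}. If the first vector of $p$ lies in $\partial D$, then
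\[
u^+(S_qp)=u^+(p).
\]
\end{lemma}

\begin{proof}
By (A2), the continuous functions $u\circ\Psi_t$ converge uniformly on $\bF_D$ as $t\downarrow0$. This gives the first assertion. Now let the first vector of $p$ be tangent to $\partial Q$, and fix $0<t\le t_0$. We approximate $p$ in two ways.

First, transport $p$ parallel to itself a short distance along the inward normal geodesic, obtaining frames $p_j\to p$. The first vector of $p_j$ is tangent to a level set of $f$ on which $f>0$. By \eqref{convex}, its geodesic does not meet $\partial Q$ during $[-t,t]$. So (A2) gives $|u(\Psi_tp_j)-u(\Psi_{-t}p_j)|\le2Lt$. Since $u$ is continuous at $\Psi_{\pm t}p$,
\[
|u(\Psi_tp)-u(\Psi_{-t}p)|\le2Lt .
\]

Second, choose frames $p_j\to p$ at $q$ whose first vectors satisfy $\langle e_1,n\rangle<0$. The orbit of $\Psi_{-t}p_j$ is regular on $[0,2t]$, has one collision, and ends at $\Psi_tS_qp_j$. By (A2) and continuity,
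\[
|u(\Psi_tS_qp)-u(\Psi_{-t}p)|\le2Lt .
\]
Hence $|u(\Psi_tS_qp)-u(\Psi_tp)|\le4Lt$, and we let $t\downarrow0$.
\end{proof}

As in \cite{BG}, we now regard an invariant function as a reduction of the structure group of the tangent bundle of a sphere of directions. Here it is enough to look at the hemisphere $D$.

\begin{proof}[Proof of Proposition~\ref{fixed}]
Let $u_0$ be a value of $u$, and let $H\subset G$ be its stabiliser. The distance from $u(p)$ to the orbit $\rho(G)u_0$ is an admissible function for the trivial representation. By Lemma~\ref{scalar} it is constant, hence zero. So $u$ and $u^+$ take values in $\rho(G)u_0\simeq G/H$.

It follows that $\{p\in\bF_D:u^+(p)=u_0\}$ is a principal $H$-bundle over $D$. Indeed, in a trivialisation of $\bF_D$ it is the pullback of $G\to G/H$ by a continuous map. Since $D$ is contractible, this bundle has a continuous section
\[
p(v)=(q;v,e_2(v),\dots,e_d(v)),\qquad u^+(p(v))=u_0\quad\text{for all }v\in D .
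\]

Let $b=(b_2,\dots,b_d)$ be any unit vector of $\bR^{d-1}$, and let $r_b\in G$ be the reflection in $b^\perp$. Since $T_vD=v^\perp$, the formula
\[
X_b(v)=\sum_{i=2}^db_i\,e_i(v)
\]
defines a continuous unit vector field tangent to $D$. Along $\partial D$, the inward unit normal of $D$ is the constant vector $n$.

We claim that $X_b(v)=-n$ for some $v\in\partial D$. Otherwise, $(1-s)X_b+sn$ would vanish nowhere on $\partial D$ for $0\le s\le1$. Inserting this homotopy in a collar of $\partial D$, we would obtain a nowhere vanishing vector field on the disc $D$ which points inward along the boundary. This contradicts the Poincar\'e--Hopf theorem.

At such a point $v$, the reflection $S_q$ fixes $v$, and it acts on $v^\perp$ with matrix $r_b$ in the basis $e_2(v),\dots,e_d(v)$. That is, $S_qp(v)=p(v)r_b$. By Lemma~\ref{sym},
\[
u_0=u^+(p(v))=u^+(p(v)r_b)=\rho(r_b)^{-1}u_0 .
\]
So $H$ contains every reflection. Reflections generate $O(d-1)$, hence $H=G$, and $u\equiv u_0$.
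\end{proof}

\section{Completing the proofs (mixing and the Bernoulli property)}\label{sec:end}

Let $\cH^s\subset L^2(\widehat m)$ be the space of functions which, outside a null set, take equal values at $\sim_s$-related frames. Define $\cH^u$ in the same way. Both spaces are closed, since a convergent sequence in $L^2$ has a subsequence which converges almost everywhere. Both are invariant under the flow.

\begin{proposition}\label{joint}
The space $\cH^s\cap\cH^u$ consists of the constants.
\end{proposition}

\begin{proof}
By taking real and imaginary parts and truncating, it is enough to consider a bounded Borel function $\phi\in\cH^s\cap\cH^u$. Let $E\subset\bF$ be a set of full measure on which $\phi$ respects both relations. Let $\cG$ be the set of $x\in\Omega$ with regular orbit such that, for $p\in\pi^{-1}(x)$, we have $(\hPhi_tp)g\in E$ for almost every $(t,g)\in\bR\times G$. This set is flow invariant, and it has full measure by Fubini's theorem.

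Given an irreducible unitary representation $(\rho,V)$, a vector $e\in V$ and $\chi\in C_c^\infty(\bR)$, put
\[
u(p)=\int_\bR\int_G\chi(t)\,\phi\big((\hPhi_tp)g\big)\,\rho(g)e\,dg\,dt .
\]
Changes of variables in $g$ and in $t$ give (A1) and (A2). If $p,p'\in\pi^{-1}\cG$ are related by $\sim_s$ or $\sim_u$, the two integrands agree for almost every $(t,g)$, which gives (A3).

By Proposition~\ref{fixed}, $u$ vanishes almost everywhere if $\rho$ is nontrivial, and is almost everywhere constant if $\rho$ is trivial. By the Peter--Weyl theorem, $\int\chi(t)\,\phi\circ\hPhi_t\,dt$ is constant for every $\chi$. Letting $\chi$ run through an approximate identity, we find that $\phi$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We deduce mixing by the version of Hopf's argument due to Babillot \cite{Bab} and Coud\`ene \cite{Co}. Let $\phi$ be continuous with compact support in the interior of $\bF$, and suppose that $\phi\circ\hPhi_{t_j}$ converges weakly, where $t_j\to+\infty$. By the Banach--Saks theorem, the limit is the almost everywhere limit of a sequence of Ces\`aro means of a subsequence. So it belongs to $\cH^s$. By density, for every $\phi\in L^2$, all weak limit points of $\phi\circ\hPhi_t$ as $t\to+\infty$ lie in $\cH^s$. Likewise, those as $t\to-\infty$ lie in $\cH^u$.

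If $\psi\perp\cH^u$, the weak limit points of $\psi\circ\hPhi_{-t}$ as $t\to+\infty$ lie both in $\cH^u$ and in its orthogonal complement, so they vanish. Hence $\langle\phi\circ\hPhi_t,\psi\rangle=\langle\phi,\psi\circ\hPhi_{-t}\rangle\to0$. This shows that the weak limit points of $\phi\circ\hPhi_t$ as $t\to+\infty$ also lie in $\cH^u$. By Proposition~\ref{joint} they are constant, and so equal to $\int\phi\,d\widehat m$. The frame flow is therefore mixing, and in particular ergodic.

By (P3), a bounded function measurable with respect to the Pinsker $\sigma$-algebra of $\Phi_t$ lifts to an element of $\cH^s\cap\cH^u$. So $\Phi_t$ is a K-flow. A hyperbolic K-flow with singularities of Katok--Strelcyn type which preserves a smooth measure is Bernoulli \cite{CH}; see also \cite{OW}. Thus $\Phi_1$ is a Bernoulli automorphism. In a measurable trivialisation of $\bF$, the map $\hPhi_1$ is an extension of $\Phi_1$ by the compact group $G$. By Rudolph's theorem \cite{Ru}, a weakly mixing compact group extension of a Bernoulli automorphism is Bernoulli. So $\hPhi_1$ is Bernoulli, that is, $\hPhi_t$ is a Bernoulli flow.
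\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
In case a), conditions (D1) and (D2) are immediate, and (D3) is the finite horizon condition. In case b), conditions (D2) and (D3) follow from negative curvature. Condition (D1) holds because, in nonpositive curvature, embedded geodesic spheres have positive definite shape operator. In both cases the table is connected.
\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{hyp} and \ref{size} (hyperbolicity and size of fronts)}\label{app}

\begin{proof}[Proof of Lemma~\ref{hyp}]
We first claim that there are $T_0,c_0>0$ such that every regular piece of orbit of duration $T_0$ contains a collision with $\cos\vf\ge c_0$, or a velocity with $-R_v\ge c_0$. Otherwise there would be trajectories defined on $[-j,j]$ along which $\cos\vf<1/j$ at all collisions, and the least eigenvalue of $-R_v$ is always less than $1/j$. The number of collisions per unit time is bounded, and each changes the velocity by at most $2/j$. So a subsequence would converge, uniformly on compact time intervals, to a geodesic $\bR\to Q$ violating (D3).

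During a flight, $B$ solves the Riccati equation $\dot B=-B^2-R_v$. At a collision, $B^+=S_qB^-S_q+\Theta$. We use the comparison principle for symmetric Riccati equations.

Since $-R_v\ge0$ and $\Theta\ge0$, the solution exists and stays nonnegative. Moreover, $B(t)\ge b>0$ implies $B(t+s)\ge(b^{-1}+s)^{-1}$ for $s\geq0$. After a collision with $\cos\vf\ge c_0$, we have $B\ge c$ by \eqref{theta}. If $-R_v\ge c_0$ at some time, then $-R_v\ge c_0/2$ on an adjacent interval of definite length in the same flight, and $B\ge c$ at the end of this interval. Together with the claim, these facts give $B(t)\ge c$ for all $t\ge t_1$, with suitable $t_1$ and $c$.

If $-R_v\le\kappa^2$ on $Q$, with $\kappa>0$, then $B\le\kappa\coth(\kappa s)$ after time $s$ without collisions. Finally, $|J|$ is continuous at collisions, and $\frac{d}{dt}|J|^2=2\langle BJ,J\rangle$ during flights. This gives the expansion estimate.
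\end{proof}

\begin{proof}[Proof of Lemma~\ref{size}]
By time reversal, it suffices to treat stable fronts.

\smallskip
\emph{The exceptional set.} Prolong each flight of a trajectory by time $t_0$ at both ends, as a geodesic of $M$. For small $\eta$, we say that the trajectory has an \emph{$\eta$-tangency at time $t$} if, on one of these prolonged flights, $f$ has a local minimum at time $t$ with $|f|\le\eta$.

The corresponding velocity belongs to the hypersurface
\[
\{(q,v):\ |f(q)|\le\eta,\ df(v)=0\}
\]
of the unit tangent bundle of $M$, whose area is $O(\eta)$. Hence the set $\cN_\eta$ of unit vectors whose geodesic crosses this hypersurface during $[-1,1]$ has measure $O(\eta)$. If a trajectory has an $\eta$-tangency at time $t$, then at some time in $t_0\mathbb Z$ within $3t_0$ of $t$ it is on the flight in question, and so lies in $\cN_\eta$. By invariance of $m$, the points with an $\eta$-tangency in a given unit time interval have measure $O(\eta)$.

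Let $\gamma>0$ be the rate of expansion in Lemma~\ref{hyp}, and let $A$ be a large constant. Let $\cE_h^s$ be the set of $x$ whose forward orbit is not regular, or has an $Ahe^{-\gamma t}$-tangency at some time $t\ge0$. Summing over unit time intervals gives $m(\cE_h^s)\le CAh$. We show that each $x\in\Omega_\ve\setminus\cE^s_h$ is the centre of a stable front of radius $h$.

\smallskip
\emph{Approximate fronts.} Choose a large $T$ with $\Phi_Tx\in\Omega_\ve$. Through $\Phi_Tx$ take a smooth front $V_T$ of fixed small radius, with shape operator between $-2$ and $-1/2$. Consider the points $y\in\Omega_{\ve/2}$ whose orbit is regular on $[0,T]$ and satisfies $\Phi_Ty\in V_T$. Let $\cW_T$ be the connected component of $x$ in this set. By Lemma~\ref{hyp} for reversed time, $\cW_T$ is an immersed front with shape operator between $-C$ and $-c$, and its tangent vectors satisfy $|J(t)|\le Ce^{-\gamma t}|J(0)|$ on $[0,T]$.

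Put $s=\min\{\ve/4,t_0\}$. If there is no collision during $[t,t+s]$, the same lemma gives $|J'(t)|\le C|J(t)|$; for $t$ close to $T$, this follows from the choice of $V_T$. If $t$ precedes a collision by less than $s$, this inequality holds at time $t-s$ instead. We then use the boundedness of the derivative of the geodesic flow over time $s$. Altogether, tangent vectors to $\cW_T$ satisfy
\begin{equation}\label{approx}
|D\Phi_tY|\le Ce^{-\gamma t}|Y|,\qquad0\le t\le T,
\end{equation}
with constants independent of $T$ and $A$.

\smallskip
\emph{Their size.} Consider a path in $\cW_T$ starting at $x$, whose projection to $Q$ has length at most $2h$. By \eqref{approx} and Lemma~\ref{disp}, the time of a collision near $t$ varies along the path by at most $Che^{-\gamma t}$. By \eqref{approx}, corresponding prolonged flights stay within $Che^{-\gamma t}$ of one another at time $t$, in both position and velocity.

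The minima of $f$ in the collar are uniformly nondegenerate, by \eqref{convex}. So their times and values depend in a uniformly Lipschitz way on the geodesic. Suppose that some trajectory of the path had a minimum with $|f|\le he^{-\gamma t}$ at a time $t$ on one of its flights, or within $t_0/2$ of it. Then the orbit of $x$ would have a $Che^{-\gamma t}$-tangency at a nearby time. For $A$ large, this is excluded by $x\notin\cE_h^s$.

Consequently, limits of such trajectories are regular on $[0,T]$. By \eqref{approx}, they end away from the edge of $V_T$. The closed intrinsic ball of radius $2h$ about $x$ in $\cW_T$ is therefore compact. Its shape operator is bounded, so for small $h$ it contains a graph over the disc of radius $h$ in $v^\perp$.

\smallskip
\emph{Passing to the limit.} By the Arzel\`a--Ascoli theorem, these graphs converge in $C^1$ along a sequence $T\to\infty$. The limit is a front with the same bounds on its shape operator. The margin $he^{-\gamma t}$ above does not depend on $T$, so all its points have regular forward orbits.

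Let $y$ be such a point, and let $t$ not be a collision time of $y$. Then $\Phi_t$ is $C^1$ near $y$. By \eqref{approx}, its restrictions to the approximating fronts near $y$ have Lipschitz constant at most $Ce^{-\gamma t}$. The same bound holds on the limit front. This is \eqref{contract}; the one-sided values at collision times follow by continuity.
\end{proof}

\end{document}
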